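\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\bG}{\mathbf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[The Local-Global Principle in Higher Rank]{On the Local-Global Principle for Thin Groups of Higher Rank}
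\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the asymptotic local-global principle, with a power saving, for linear forms on every thin group which has $\Q$-simple Zariski closure and contains a quadratic unipotent. The rank and the critical exponent are arbitrary.
\end{abstract}
\maketitle

\section{Introduction}

A subgroup $\G<\SL_n(\Z)$ is \emph{thin} if it has infinite index in the integer points of its Zariski closure. Let $f$ be a linear form in the matrix entries with integer coefficients, such as a single entry or the trace. An integer is \emph{represented} if it lies in $f(\G)$. It is \emph{admissible} if, for every $q\ge1$, it is congruent modulo $q$ to a represented integer. A basic Diophantine question about thin groups is how far these two notions differ; see \cite{Kon13,Sar14} for background.

\begin{problem}\label{prob}
For which $\G$ and $f$ is almost every admissible integer represented? When does the number of exceptions admit a power saving?
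\end{problem}

In rank one, much has been achieved by the circle method. Bourgain and Kontorovich treated subgroups of $\SL_2(\Z)$ with critical exponent near $1$ \cite{BK10}, Zaremba's problem \cite{BK14a}, and Apollonian packings \cite{BK14b}; see also \cite{FSZ19}. For subgroups of $\SL_2(\Z)$ with a parabolic element, Zhang \cite{Zha20} handled matrix coefficients when the exponent exceeds $5/6$, and Kontorovich and Zhang \cite{KZ24a} handled traces.

Many natural thin groups have higher rank. A standard example is the monodromy group of the Dwork family of quintic threefolds, generated by the companion matrices of
\begin{equation}\label{eq:dwork}
(t-1)^4\qquad\text{and}\qquad t^4+t^3+t^2+t+1 .
\end{equation}
It is Zariski dense in $\Sp_4$ \cite{BH89}, and thin \cite{BT14}. The closest earlier result that we know in higher rank is \cite{KZ24b}. It concerns one linear form on a subsemigroup of the $(2,5,\infty)$ triangle group, whose Zariski closure is a form of $\SL_2\times\SL_2$, and bounds the exceptions up to $X$ by $O(X/(\log X)^{1/40})$.

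Call $u\neq1$ a \emph{quadratic unipotent} if $(u-1)^2=0$. We settle Problem \ref{prob} for groups which have simple Zariski closure and contain such an element.

\begin{thm}\label{thm:main}
Let $\G<\SL_n(\Z)$ have connected, almost $\Q$-simple Zariski closure, and suppose that $\G$ contains a quadratic unipotent. Let $f$ be an integral linear form which is not constant on $\G$. Then there is an $\eta>0$ such that
$$
\#\{|m|\le X:\ m\text{ is admissible but not represented}\}\ \ll\ X^{1-\eta}.
$$
\end{thm}

The proof also describes the admissible set, and shows that it has positive density.

\begin{thm}\label{thm:local}
Under the same hypotheses, the admissible integers form a finite, nonempty union of residue classes.
\end{thm}

A \emph{transvection} is a quadratic unipotent $u$ for which $u-1$ has rank one. Every minor of $u^z$ then has degree at most one in $z$, so $u$ remains a quadratic unipotent on the exterior algebra of $\Z^n$. Applying the theorems to that representation gives the following.

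\begin{cor}\label{cor}
Let $\G<\SL_n(\Z)$ be Zariski dense in $\SL_n$ or in the symplectic group of a nondegenerate rational form, and suppose that $\G$ contains a transvection. Then Theorems \ref{thm:main} and \ref{thm:local} hold for every integral linear combination of minors which is not constant on $\G$.
\end{cor}

This covers each nonconstant coefficient of the characteristic polynomial, as well as $\det(\g-1)$. It applies to every integral hypergeometric group with symplectic Zariski closure, since the quotient of the two companion matrices is a transvection. In particular it applies to \eqref{eq:dwork}.

The word ``quadratic'' cannot be removed from Theorem \ref{thm:main}.

\begin{thm}\label{thm:fail}
Let $n\ge3$ and $\eps>0$. There is a Zariski dense subgroup $\G<\SL_n(\Z)$, generated by finitely many elements with $(u-1)^3=0$, for which the form $f(\g)=\g_{11}$ represents only $O(X^{1/2+\eps})$ integers $|m|\le X$, although a full residue class is admissible.
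\end{thm}

We now outline the proof of Theorem \ref{thm:main}. If $u=1+N$, then
$$
f(u^z\g)=f(\g)+z\,f(N\g),
$$
so each $\g$ supplies a progression of represented integers. As in \cite[\S4]{KZ24b}, we use a second unipotent to make the modulus a fixed number times a prime. Each such progression removes a class modulo that prime from the exceptional set, and we then apply the large sieve, as Vaughan \cite{Vau70} did for the Erd\H os--Straus equation.

For a power saving we need $W^{1+\delta}$ \emph{distinct} progressions with moduli up to $W$. A version of Beardon's argument \cite{Bea68} produces that many group elements. The difficulty is that a progression records only two linear forms in $\g$, and in higher rank this projection has large fibers. The main step, Proposition \ref{prop:main}, factors the projection into boundedly many stages. At each stage we spread the points along very long unipotent lines, and show that the images of these lines barely overlap. The growth exponent drops each time, but it stays above $1$.

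\begin{rmk}
No spectral gap or expansion property is used, and $\G$ need not be finitely generated. The exponent $\eta$ depends on $\G$ and $f$. The implied constant is ineffective, because we use Siegel's theorem.
\end{rmk}

\begin{rmk}
Because of the power saving, if one of the classes in Theorem \ref{thm:local} is coprime to its modulus, then almost every admissible \emph{prime} is represented.
\end{rmk}

\begin{rmk}
We do not prove that the exceptional set is finite. In the related settings of \cite{HKRS24,RS24}, reciprocity laws make it infinite. Our method also gives no positive result for groups without unipotents.
\end{rmk}

\section{Linear Forms and Unipotent Lines}\label{sec:forms}

Until \S\ref{sec:fail}, let $\G$, $u$ and $f$ be as in Theorem \ref{thm:main}. Let $\bG$ be the Zariski closure of $\G$, and let $\fg$ be its Lie algebra, which is simple over $\Q$. Put
$$
\cN=\{\g(u-1)\g^{-1}:\g\in\G\}\subset\fg .
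$$
For $M\ge1$, let $\Delta_M<\G$ be generated by the elements $1+MN$, $N\in\cN$, and write $\Delta=\Delta_1$.

\begin{lem}\label{lem:generic}
For any field $k\supset\Q$, the set $\cN$ is not contained in a finite union of proper subspaces of $\fg\otimes k$. Each $\Delta_M$ is Zariski dense in $\bG$.
\end{lem}
\begin{proof}
The $\Q$-span of $\cN$ is a nonzero ideal, so it is $\fg$. Also $\cN$ is Zariski dense in a conjugacy class, which is geometrically irreducible. This proves the first claim. The Lie algebra of the closure of $\Delta_M$ contains $\cN$, which proves the second.
\end{proof}

We say that a property holds for \emph{generic} $N$ if it holds for all $N\in\cN$ outside such a finite union. Finitely many generic properties, over one field $k$, can be imposed at once.

For $Y\in\fg$ and a rational function $\rho$ on $\bG$, let $\partial_Y\rho(x)=\frac d{dt}\rho(e^{tY}x)|_{t=0}$. If $\rho$ is nonconstant, then $\partial_N\rho\neq0$ for generic $N$. If $\phi$ is a linear form and $N\in\cN$, then $\partial_N\phi(x)=\phi(Nx)$, and so
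\begin{equation}\label{eq:line}
\phi((1+zN)x)=\phi(x)+z\,\partial_N\phi(x),\qquad \partial_N^2\phi=0 .
\end{equation}

Let $\cL$ be the $\Q$-span of the functions $x\mapsto f(gxh)$ on $\bG$, for $g,h\in\G$. Its elements are restrictions of rational linear forms. We may assume that
\begin{equation}\label{eq:noconst}
\cL\text{ contains no nonzero constant.}
\end{equation}
Indeed, by complete reducibility $f=c+f_0$, where $c$ is a constant and the two-sided translates of $f_0\in\cL$ span a space with no nonzero constant. Choose $D\ge1$ so that $Df_0$ is an integral form. Then $m$ is admissible, or represented, for $f$ exactly when $D(m-c)$ is so for $Df_0$. We replace $f$ by $Df_0$.

Only finitely many subspaces of $\cL$ are stable under two-sided translation, since they are annihilators of ideals in the semisimple algebra spanned by $\G$. Call $A\in\cL$ \emph{full} if it lies in none of the proper ones. Thus $f$ is full.

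\begin{lem}\label{lem:full}
If $A$ is full, then $\partial_NA$ is full for generic $N$.
\end{lem}
\begin{proof}
Let $\mathcal M\subsetneq\cL$ be stable under two-sided translation. If $\partial_YA\in\mathcal M$ for all $Y\in\fg$, then $A$ gives a nonzero vector of $\cL/\mathcal M$ fixed by left translation. By complete reducibility, this contradicts \eqref{eq:noconst}. So $\{Y:\partial_YA\in\mathcal M\}$ is a proper subspace of $\fg$.
\end{proof}

Finally, fix a basis of $\cL$, and let $\|\g\|>0$ be the largest absolute value of a basis element at $\g\in\G$. For fixed $\phi\in\cL$, $N\in\cN$ and $g,h\in\G$, we have
\begin{equation}\label{eq:norm}
|\phi(\g)|\ll\|\g\|,\qquad \|g\g h\|\asymp\|\g\|,\qquad \|(1+zN)\g\|\ll(1+|z|)\|\g\| .
\end{equation}

\section{Local Obstructions}\label{sec:local}

Let $\widehat\G$ be the closure of $\G$ in $\SL_n(\widehat\Z)$, and write its elements as $x=(x_p)_p$. By compactness, an integer is admissible exactly when it lies in $f(\widehat\G)$. Let $\G_p$ and $\overline\Delta_p$ be the closures of $\G$ and $\Delta$ in $\SL_n(\Z_p)$. We say that $A\in\cL$ is \emph{a unit at} $x\in\widehat\G$ if $A(x_p)\in\Z_p^\times$ for every $p$.

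\begin{lem}\label{lem:product}
If $x\in\widehat\G$ and $g_p\in\overline\Delta_p$ for each $p$, then $(g_px_p)_p\in\widehat\G$.
\end{lem}
\begin{proof}
The group $\widehat\G$ contains $1+zN$ for all $N\in\cN$ and $z\in\widehat\Z$, in particular for $z$ supported at a single prime. Being closed, it contains $\prod_p\overline\Delta_p$.
\end{proof}

\begin{lem}\label{lem:null}
\textup{(a)} Suppose that $\phi_1,\dots,\phi_k\in\cL$ have no common zero on $\bG$. For all but finitely many $p$, at each point of $\G_p$ some $\phi_i$ takes a value in $\Z_p^\times$.

\textup{(b)} Let $\phi\in\cL$ be nonzero. For all but finitely many $p$, and every $y\in\G_p$, there is a $g\in\Delta$ with $\phi(gy)\in\Z_p^\times$.
\end{lem}
\begin{proof}
For (a), the Nullstellensatz gives $\sum h_i\phi_i=1$ with $h_i\in\Q[\bG]$, and we exclude the primes in the denominators of the $h_i$ and $\phi_i$. For (b), the functions $\phi(g\,\cdot)$, $g\in\Delta$, have no common zero, because $\Delta$ is Zariski dense. Apply (a) to a finite spanning subset of them.
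\end{proof}

\begin{prop}\label{prop:local}
Let $N\in\cN$ be such that $F=\partial_Nf\ne0$, and let $m\in f(\widehat\G)\subset\widehat\Z$. There are an integer $Q\ge1$ and a point $x\in\widehat\G$ such that $F/Q$ is a unit at $x$ and $f(x)\equiv m\pmod Q$.
\end{prop}
\begin{proof}
Write $m=f(y)$, and let $S$ be the set of primes excluded in Lemma \ref{lem:null}(b) for $F$. For $p\notin S$, choose $x_p\in\Delta y_p$ with $F(x_p)\in\Z_p^\times$. For $p\in S$, we will find $x_p\in\overline\Delta_p\,y_p$ with
\begin{equation}\label{eq:smooth}
f(x_p)=m_p,\qquad F(x_p)\neq0 .
\end{equation}
By Lemma \ref{lem:product}, we may then take $x=(x_p)_p$ and $Q=\prod_{p\in S}p^{v_p(F(x_p))}$.

The function $f$ is not constant on $\Delta y_p$. Take a shortest word $g$ in the elements $1\pm N'$, $N'\in\cN$, with $f(gy_p)\ne m_p$, and delete its leftmost letter. This gives $y'\in\Delta y_p$ with $f(y')=m_p$ and $\partial_{N'}f(y')\neq0$ for some $N'$, hence for generic $N'$.

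The rational function $\rho=(f-m_p)/F$ over $\Q_p$ is nonconstant, since $\partial_N\rho=1$. So we can fix $N'$ with both $\partial_{N'}f(y')\ne0$ and $\partial_{N'}\rho\ne0$. The second condition says that
$$
D=F\,\partial_{N'}f-(f-m_p)\,\partial_{N'}F
$$
is a nonzero function. Each $\Delta_{p^j}y'$ is Zariski dense, so there are points $y''\in\Delta y'$ arbitrarily close to $y'$ with $D(y'')\neq0$. If $y''$ is close enough, then
$$
z=\frac{m_p-f(y'')}{\partial_{N'}f(y'')}\in\Z_p .
$$
Put $x_p=(1+zN')y''$. By \eqref{eq:line}, $f(x_p)=m_p$ and $F(x_p)=D(y'')/\partial_{N'}f(y'')$, which gives \eqref{eq:smooth}.
\end{proof}

\section{Superlinear Growth}\label{sec:growth}

A subspace $E\subset\cL$ \emph{separates} a subset of $\G$ if no two elements of the subset agree on all the functions in $E$. We call $E$ \emph{invariant} if it is stable under left translation, or equivalently under every $\partial_Y$.

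\begin{Def}
Let $A\in\cL$, and let $E\subset\cL$ be a subspace. A family of finite sets $\Sigma_W\subset\G$, indexed by all large real $W$, is \emph{$(A,E)$-abundant} if $E$ separates each $\Sigma_W$ and there are $C,\delta>0$ such that
$$
\#\Sigma_W\ge W^{1+\delta},\qquad\text{and}\qquad C^{-1}\|\g\|\le|A(\g)|\le W\quad\text{for all }\g\in\Sigma_W .
$$
\end{Def}

After reindexing, it is enough to have $\#\Sigma_W\gg W^b$ and $\|\g\|\ll|A(\g)|\ll W^a$ for some $b>a>0$. From now on, implied constants may depend on all the fixed data, but not on $W$.

\begin{lem}\label{lem:growth}
Let $A$ be full, let $E\neq0$ be invariant, and let $R\in\Q[\bG]$ be nonzero. For any $x\in\widehat\G$ and $M\ge1$, there is an $(A,E)$-abundant family whose elements satisfy $\g\equiv x\pmod M$ and $R(\g)\neq0$.
\end{lem}
\begin{proof}
By \eqref{eq:noconst}, the simple Lie algebra $\fg$ acts faithfully on $E$, so the form $\operatorname{tr}_E(\partial_Y\partial_{Y'})$ is nondegenerate. Since $\cN$ spans $\fg$, there are $N_1,N_2\in\cN$ for which $\partial_{N_1}\partial_{N_2}$ has a nonzero eigenvalue on $E\otimes\C$. Multiply $N_1$ and $N_2$ by a large multiple of $M$. Then $u_i=1+N_i$ lies in $\Delta_M$, and the eigenvalue is $\lambda^2$ with $|\lambda|\ge10$. Let $\phi$ be an eigenfunction, and let $\psi=\lambda^{-1}\partial_{N_2}\phi$. Then
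$$
\partial_{N_1}\phi=0,\qquad\partial_{N_1}\psi=\lambda\phi,\qquad\partial_{N_2}\phi=\lambda\psi,\qquad\partial_{N_2}\psi=0 .
$$
Where $(\phi,\psi)\ne(0,0)$, put $\xi=\psi/\phi\in\mathbb P^1(\C)$. Left multiplication by $u_1$ adds $\lambda$ to $\xi$, and left multiplication by $u_2$ adds $\lambda$ to $1/\xi$. For $a\ge1$, let $h_a=u_1^au_2$. It acts on $\xi$ by a M\"obius transformation, and
$$
|\xi(y)|\ge1\quad\Longrightarrow\quad|\xi(h_ay)-a\lambda|\le1/9 .
$$
These discs are disjoint and lie in $|\xi|\ge1$. So if $|\xi(y)|\ge1$, distinct words $h$ of the same length in the $h_a$ give distinct values $\xi(hy)$.

Next we count words. By \eqref{eq:norm}, there is a $C_0\ge2$ with $\|h_ay\|\le C_0a\|y\|$. Choose $T$ with $\sum_{a\le T}(C_0a)^{-1}\ge2$, and let $k$ be maximal with $(C_0T)^{k+1}\le W$. Let $\mathcal H$ be the set of words $h_{a_0}h_{a_1}\cdots h_{a_k}$ with
$$
a_1,\dots,a_k\le T,\qquad\prod_{i=0}^kC_0a_i\le W .
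$$
Then $\|h\|\ll W$ on $\mathcal H$. Summing over $a_0$ first,
$$
\#\mathcal H\ \ge\ \frac W{2C_0}\Big(\sum_{a\le T}\frac1{C_0a}\Big)^k\ \gg\ W^{1+\log2/\log(C_0T)} .
$$

It remains to make $A$ large and $R$ nonzero. Let $\Omega$ be the set of $g'\in\G$ with $g'\equiv x\pmod M$ at which $\xi$ is defined and $|\xi|\ge1$. Every $g'\equiv x\pmod M$ with $\phi(g')\ne0$ lies in $\Omega\cup u_1^{-1}\Omega$, so $\Omega$ is Zariski dense. For $y\in\G$ and a $\Q$-linear map $\ell:\cL\to\R$, consider the function
$$
(g,g')\longmapsto\ell\big(A(g\,\cdot\,g')\big)\,R(gyg')
$$
on $\bG\times\bG$. It is nonzero when $\ell\ne0$, because $A$ is full. All these functions lie in one finite-dimensional space, so there is a finite set $\mathcal F\subset\Delta_M\times\Omega$ on which no nonzero one vanishes identically.

Let $\mathcal F_y$ be the part of $\mathcal F$ where $R(gyg')\ne0$. Then $\ell\mapsto\max_{\mathcal F_y}|\ell(A(g\,\cdot\,g'))|$ is a norm, and only finitely many norms arise as $y$ varies. Taking $\ell$ to be evaluation at $y$, we find for each $y$ a pair $(g,g')\in\mathcal F$ with
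$$
|A(gyg')|\gg\|y\|,\qquad R(gyg')\ne0 .
$$
One pair serves a proportion at least $1/\#\mathcal F$ of the words $y\in\mathcal H$. The corresponding elements $gyg'$ are separated by $E$, since the values $\xi(yg')$ are distinct and $E$ is invariant. They form the required family.
\end{proof}

In order to find primes later, we need to remove common factors.

\begin{lem}\label{lem:coprime}
Let $A,E,R$ be as in Lemma \ref{lem:growth}, and let $\phi_1,\dots,\phi_k\in\cL$, with $\phi_1,\phi_2$ linearly independent. There is an $M_0\ge1$ such that, for every multiple $M$ of $M_0$ and every $x\in\widehat\G$, the family in Lemma \ref{lem:growth} can be chosen so that the numbers $\phi_1(\g),\dots,\phi_k(\g)$ lie in $\Z[1/M]$ and have no common prime factor $p\nmid M$.
\end{lem}
\begin{proof}
We always take $M_0$ divisible by the denominators of the $\phi_i$, and use downward induction on the dimension of their span. If the span is invariant, then the $\phi_i$ have no common zero on $\bG$, and Lemmas \ref{lem:null}(a) and \ref{lem:growth} suffice.

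Otherwise choose a generic $N$, and write $\partial=\partial_N$. Then $A'=\partial A$ is full, the span of the $\phi_i$ is not stable under $\partial$, and
$$
D=\phi_1\partial\phi_2-\phi_2\partial\phi_1\neq0 .
$$
Apply the induction hypothesis to $A'$, $E$, $RD$, and the list of all the $\phi_i$ and $\partial\phi_i$. This gives $M_0$, and a family $\Sigma_W$ with some exponent $\delta$. Put $\eps=\delta/4$.

For $\g\in\Sigma_W$, consider the elements $\g_j=(1+MjN)\g$. If a prime $p\nmid M$ divides every $\phi_i(\g_j)$, then it divides $D(\g)$. For each such $p$, this happens for at most one class of $j$ modulo $p$, because $p$ does not divide all the $\phi_i(\g)$ and $\partial\phi_i(\g)$.

Now $D(\g)$ is nonzero, has bounded denominator, and is $O(W^2)$. So the number $\nu$ of these primes satisfies $2^\nu=W^{o(1)}$. By inclusion-exclusion, among any $J$ consecutive values of $j$, at least $J/(\nu+1)-2^\nu$ avoid all the bad classes. Also $R(\g_j)$ is a nonzero polynomial in $j$ of bounded degree. Hence some $j\in[W^\eps,2W^\eps]$ avoids the bad classes and has $R(\g_j)\neq0$.

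One value of $j$ serves $\gg W^{1+\delta-\eps}$ elements $\g$. The resulting $\g_j$ are separated by $E$, since $E$ is invariant. By \eqref{eq:line} and \eqref{eq:norm},
$$
\|\g_j\|\ll j\,|A'(\g)|\asymp|A(\g_j)|\ll W^{1+\eps}.
$$
As $\delta-\eps>\eps$, they form an $(A,E)$-abundant family.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use two results from analytic number theory. The first is the quantitative form of Linnik's theorem, combined with Siegel's theorem; see \cite[Chapter 18]{IK04} or \cite{May13}. There is an absolute constant $L$ such that, if $\gcd(a,q)=1$ and $W\ge\max(2,q^L)$, then for every $\eps>0$,
\begin{equation}\label{eq:linnik}
\#\{p\le W:\ p\equiv a\ (\mathrm{mod}\ q)\}\ \gg_\eps\ W^{1-\eps}/q .
\end{equation}
The second is the large sieve \cite[Theorem 7.14]{IK04}. If a set of integers $\mathcal E\subset[-X,X]$ misses $\omega(p)$ classes modulo each prime $p\le W$, then
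\begin{equation}\label{eq:sieve}
\#\mathcal E\cdot\sum_{p\le W}\frac{\omega(p)}p\ \ll\ X+W^2 .
\end{equation}

In the next proposition, $E$ is no longer assumed to be invariant. Condition (3) is there to carry the induction.

\begin{prop}\label{prop:main}
Let $A$ be full, and let $E\subset\cL$ be a subspace with $A\in E$ and $\dim E\ge2$. Suppose that $A$ is a unit at $x\in\widehat\G$. Let $M\ge1$, and let $\cR$ be a finite set of nonconstant rational functions on $\bG$ over $\Q$. Then there is an $(A,E)$-abundant family $\Sigma_W$ such that:
\begin{enumerate}
\item $\g\equiv x\pmod M$ for all $\g\in\Sigma_W$;
\item $A(\g)$ is a prime in $[W^{9/10},W]$ for all $\g\in\Sigma_W$;
\item each $\rho\in\cR$ is defined on $\Sigma_W$, and takes no value there more than $W^{1/2}$ times.
\end{enumerate}
\end{prop}
\begin{proof}
We use downward induction on $\dim E$, noting that $E=\cL$ is invariant. Choose a generic $N$, and write $\partial=\partial_N$. Then $A'=\partial A$ is full, and $\partial\rho\neq0$ for all $\rho\in\cR$. If $E$ is not invariant, we also require that $E'=E+\partial E$ be larger than $E$.

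Write each $\rho\in\cR$ as a quotient $a_\rho/b_\rho$ of regular functions, and put
$$
R=\prod_{\rho\in\cR}b_\rho\,(b_\rho\,\partial a_\rho-a_\rho\,\partial b_\rho)\neq0 .
$$
If $R(\g)\ne0$, then on the line $\{(1+zN)\g\}$ each $b_\rho$ has $O(1)$ zeros, and each $\rho$ takes every value $O(1)$ times. Let $d$ be a common denominator for the coefficients of $A$; it also serves for $A'$.

Put $V=W^{1/K}$, where $K=\max(5,2L)$. We will construct a multiple $M'$ of $M$ and a number $\delta\in(0,1]$, both independent of $W$, and a set $\Sigma'\subset\G$ of $\lfloor V^{1+\delta}\rfloor$ elements. For $\g\in\Sigma'$, write
$$
q_\g=M'|A'(\g)|,\qquad\cP_\g=\{y=(1+zN)\g:\ z\in M'\Z,\ |A(y)|\le W\}.
$$
Each $\g\in\Sigma'$ will have the following properties.
\begin{enumerate}
\item[(a)] $\g\equiv x\pmod M$, $R(\g)\neq0$, and $\|\g\|\ll|A'(\g)|\ll V$.
\item[(b)] $A(\g)$ and $q_\g$ are coprime integers.
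\item[(c)] At most $O(V^{-1/4}W/q_\g)$ elements of $\cP_\g$ agree on $E$ with an element of some $\cP_{\g'}$, where $\g'\in\Sigma'$ and $\g'\ne\g$.
\end{enumerate}

\smallskip
\noindent\emph{These properties suffice.}
By \eqref{eq:line}, $A$ maps $\cP_\g$ bijectively onto the integers in $[-W,W]$ congruent to $A(\g)$ modulo $q_\g$. By (b) and \eqref{eq:linnik} with $\eps=\delta/(8K)$, there are $\gg V^{-\delta/8}W/q_\g$ primes among them. Discard the primes below $W^{9/10}$, the zeros of the $b_\rho$, and the elements counted in (c). This removes a negligible proportion. Let $\Sigma_W$ be the union of what remains. Then $E$ separates $\Sigma_W$, and
$$
\#\Sigma_W\gg V^{1+\delta}\cdot V^{-\delta/8}\,W/V=W^{1+7\delta/(8K)}.
$$
For $y=(1+zN)\g\in\Sigma_W$, we have $A(y)\ge W^{9/10}$, while $A(\g)\ll V$. Hence $z\neq0$ and
$$
\|y\|\ll|z|\,\|\g\|\ll|zA'(\g)|\asymp A(y).
$$
So the family is abundant, and (1) and (2) are clear. Each $\rho\in\cR$ takes any one value $O(\#\Sigma')=O(V^2)$ times, which gives (3).

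\smallskip
\noindent\emph{Construction when $E$ is invariant.}
The forms $A$ and $A'$ are linearly independent, because $\partial A\neq0$ and $\partial A'=0$. Apply Lemma \ref{lem:coprime} to the full form $A'$, with $E$, $R$, and the list $A,A'$. Take the modulus to be $M'=d^2MM_0$ and the size parameter to be $V$. The resulting elements satisfy (a).

Since $A(\g)-A(x)\in dMM_0\widehat\Z$ and $A$ is a unit at $x$, the number $A(\g)$ is an integer prime to $M'$. No prime $p\nmid M'$ divides both $A(\g)$ and $A'(\g)$. This gives (b).

Call $\g$ and $\g'$ equivalent if $\g'$ agrees on $E$ with $(1+zN)\g$ for some $z\in\Z$. This is an equivalence relation because $E$ is invariant. As $A,A'\in E$, it implies
$$
A'(\g')=A'(\g),\qquad A(\g')=A(\g)+zA'(\g),
$$
and so $z=O(1)$ by (a). Since $E$ separates our set, the classes have bounded size. Keep one element of each class. Then there are no coincidences at all in (c), and any subset of size $\lfloor V^{1+\delta}\rfloor$, for a small $\delta$, serves as $\Sigma'$.

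\smallskip
\noindent\emph{Construction when $E$ is not invariant.}
We first adjust the point $x$. Let $S$ consist of the primes dividing $dM$ and those excluded in Lemma \ref{lem:null}(b) for $A'$. For $p\notin S$, choose $x'_p\in\Delta x_p$ with $A'(x_p')\in\Z_p^\times$. For $p\in S$, use Lemma \ref{lem:generic} to choose $x'_p\in\Delta_{pdM}\,x_p$ with $A'(x'_p)\neq0$.

Then $x'\in\widehat\G$ by Lemma \ref{lem:product}, we have $x'\equiv x\pmod M$, and $A(x'_p)\in\Z_p^\times$ for $p\in S$. There is a positive rational number $Q$, composed of primes in $S$, such that $A'/Q$ is a unit at $x'$; note that $dQ\in\Z$. Put $M'=dM\prod_{p\in S}p$.

Next choose $B\in E$ independent of $A$. By \eqref{eq:noconst}, the functions
$$
\partial B/A'\qquad\text{and}\qquad B-A\,\partial B/A'
$$
are not both constant. Let $\sigma$ be a nonconstant one. The function $A/A'$ is also nonconstant, since $\partial(A/A')=1$. Apply the induction hypothesis to $A'/Q$, $E'$, $x'$, $M'$, and the functions $\sigma$, $A/A'$ and $R$ (omitting $R$ if it is constant), with size parameter $V$. We obtain at least $V^{1+\delta'}$ elements $\g$, for some $\delta'>0$. They are separated by $E'$, and satisfy
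$$
A'(\g)=Qp_\g,\qquad\|\g\|\ll p_\g,
$$
where $p_\g\in[V^{9/10},V]$ is prime. Thus $q_\g=M'Qp_\g$.

The congruence $\g\equiv x'\pmod{M'}$ makes $A(\g)$ an integer with no prime factor in $S$. If $p_\g\mid A(\g)$, then $A(\g)/A'(\g)$ lies in a fixed finite set, because $A(\g)\ll p_\g$. By (3), this happens for only $O(V^{1/2})$ elements, and the same bound holds for $R(\g)=0$. After discarding these, (a) and (b) hold.

Evaluation maps $\{(1+zN)\g:z\in\Q\}$ onto an affine line $\Lambda_\g$ in the dual space $E^*$, and $A$ is a coordinate on this line. The line $\Lambda_\g$ and the numbers $A(\g)$, $A'(\g)$ together determine the value at $\g$ of every function in $E'$, and so they determine $\g$. Since $A(\g)\ll q_\g$, only $O(1)$ elements can share the triple
$$
\big(\Lambda_\g,\ p_\g,\ A(\g)\bmod q_\g\big).
$$
Keep one element for each triple, and let $\Sigma'$ be a subset of size $\lfloor V^{1+\delta}\rfloor$, where $\delta=\min(1,\delta'/2)$.

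To check (c), fix $\g$ and consider three kinds of $\g'\neq\g$.
\begin{itemize}
\item If $\Lambda_{\g'}\ne\Lambda_\g$, the two lines share at most one point. All such $\g'$ together account for at most $V^2$ elements of $\cP_\g$.
\item If $\Lambda_{\g'}=\Lambda_\g$ and $p_{\g'}=p_\g$, then $A$ lies in different classes modulo $q_\g$ on $\cP_\g$ and $\cP_{\g'}$. There is no coincidence.
\item If $\Lambda_{\g'}=\Lambda_\g$ and $p_{\g'}\neq p_\g$, then the common values of $A$ lie in one class modulo $q_\g p_{\g'}$, so they number $O(V^{-9/10}W/q_\g)$. Here $\sigma(\g')=\sigma(\g)$, because $\sigma$ is the slope or the intercept of $B$ as a function of $A$ on the line. By (3), there are at most $V^{1/2}$ such $\g'$.
\end{itemize}
The total is $O(V^2+V^{-2/5}W/q_\g)$. Since $W\ge V^5$ and $q_\g\ll V$, this proves (c).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:local}]
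By Lemma \ref{lem:full}, we can fix $N\in\cN$ with $F=\partial_Nf$ full. By Proposition \ref{prop:local} and the compactness of $f(\widehat\G)$, the admissible integers are covered by finitely many classes $m_0\bmod Q$, each with a point $x\in\widehat\G$ such that $F/Q$ is a unit at $x$ and $f(x)\equiv m_0\pmod Q$. Fix one of these classes, and let $\mathcal E$ be the set of its unrepresented elements in $[-X,X]$.

Apply Proposition \ref{prop:main} with $A=F/Q$, $E=\Q F+\Q f$, $M=Q$, $\cR=\emptyset$ and $W=X^{1/2}$. Let $\g\in\Sigma_W$ and $p=A(\g)$; for large $X$ we have $p\nmid Q$. By \eqref{eq:line}, every integer
$$
f\big((1+zN)\g\big)=f(\g)+zQp,\qquad z\in\Z,
$$
is represented. Since $f(\g)\equiv m_0\pmod Q$, the set $\mathcal E$ misses the class $f(\g)\bmod p$.

The pairs $(A(\g),f(\g))$ are distinct, and $f(\g)\ll A(\g)$. So each class modulo $p$ arises $O(1)$ times, and
$$
\sum_{p\le W}\frac{\omega(p)}p\gg\frac{\#\Sigma_W}W\ge W^\delta .
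$$
Now \eqref{eq:sieve} gives $\#\mathcal E\ll X^{1-\delta/2}$. Summing over the finitely many classes proves Theorem \ref{thm:main}.

It also follows that every subprogression of $m_0\bmod Q$ contains a represented integer. Hence the whole class is admissible, which proves Theorem \ref{thm:local}.
\end{proof}

\section{Unipotents of Higher Order}\label{sec:fail}

In this section we prove Theorem \ref{thm:fail}, by a ping-pong argument.

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Write $f(\g)=\ell(\g v)$, where $v$ is the first basis vector and $\ell$ is the first coordinate. Take a nilpotent integer matrix with one Jordan block of size $3$ and all others of size $1$. Let $N_1,\dots,N_k$ be conjugates of it under $\SL_n(\Z)$, where $k=n^2-1$. Each $N_i^2$ has rank one, say $N_i^2w=\phi_i(w)e_i$.

By Zariski density, the conjugates can be chosen so that they span $\mathfrak{sl}_n$, and so that $\ell(e_i)$, $\phi_i(v)$ and $\phi_i(e_j)$, for $i\ne j$, are all nonzero. For a large even integer $M$, let $\G$ be generated by the matrices $u_i=\exp(MN_i)$. This group is Zariski dense in $\SL_n$.

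Let $\mathcal C_i\subset\R^n$ be a narrow double cone around $\R e_i$, on which $|\ell(w)|\gg|w|$ and $|\phi_j(w)|\gg|w|$ for $j\neq i$. For integers $a\ne0$,
$$
u_j^aw=\tfrac12M^2a^2\big(\phi_j(w)e_j+O(|w|/M)\big).
$$
So for large $M$, the element $u_j^a$ maps $v$, and each $\mathcal C_i$ with $i\ne j$, into $\mathcal C_j$. In doing so it multiplies lengths by at least $cM^2a^2$, where $c>0$ does not depend on $M$. For a reduced word $\g=u_{i_1}^{a_1}\cdots u_{i_r}^{a_r}$ it follows that
$$
|f(\g)|\gg\prod_{j=1}^rcM^2a_j^2 .
$$
With $s=1/2+\eps$, we obtain
$$
\sum_{\g\in\G}|f(\g)|^{-s}\ll\sum_{r\ge0}\big(2k\,\zeta(2s)\,(cM^2)^{-s}\big)^r,
$$
which converges when $M$ is large. Thus $f$ represents $O(X^s)$ integers $|m|\le X$.

On the other hand, strong approximation \cite{MVW84} says that a finitely generated Zariski dense subgroup of $\SL_n(\Z)$ has open closure in $\SL_n(\widehat\Z)$. Let $T$ be an integer matrix with $T^2=0$ and $T_{11}=1$. For some $q\ge1$, the closure of $\G$ contains $1+qzT$ for all $z\in\Z$. Hence every $m\equiv1\pmod q$ is admissible.
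\end{proof}

\begin{thebibliography}{HKRS24}

\bibitem[Bea68]{Bea68} A.~F. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. (3) \textbf{18} (1968).

\bibitem[BH89]{BH89} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989).

\bibitem[BK10]{BK10} J.~Bourgain and A.~Kontorovich, \emph{On representations of integers in thin subgroups of $\SL_2(\Z)$}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[BK14a]{BK14a} J.~Bourgain and A.~Kontorovich, \emph{On Zaremba's conjecture}, Ann. of Math. (2) \textbf{180} (2014).

\bibitem[BK14b]{BK14b} J.~Bourgain and A.~Kontorovich, \emph{On the local-global conjecture for integral Apollonian gaskets}, Invent. Math. \textbf{196} (2014).

\bibitem[BT14]{BT14} C.~Brav and H.~Thomas, \emph{Thin monodromy in $\Sp(4)$}, Compos. Math. \textbf{150} (2014).

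\bibitem[FSZ19]{FSZ19} E.~Fuchs, K.~E. Stange, and X.~Zhang, \emph{Local-global principles in circle packings}, Compos. Math. \textbf{155} (2019).

\bibitem[HKRS24]{HKRS24} S.~Haag, C.~Kertzer, J.~Rickards, and K.~E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. (2) \textbf{200} (2024).

\bibitem[IK04]{IK04} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[Kon13]{Kon13} A.~Kontorovich, \emph{From Apollonius to Zaremba: local-global phenomena in thin orbits}, Bull. Amer. Math. Soc. \textbf{50} (2013).

\bibitem[KZ24a]{KZ24a} A.~Kontorovich and X.~Zhang, \emph{On length sets of subarithmetic hyperbolic manifolds}, Math. Ann. \textbf{389} (2024).

\bibitem[KZ24b]{KZ24b} A.~Kontorovich and X.~Zhang, \emph{On the local-global conjecture for combinatorial period lengths of closed billiards on the regular pentagon}, arXiv:2409.10682.

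\bibitem[May13]{May13} J.~Maynard, \emph{On the Brun--Titchmarsh theorem}, Acta Arith. \textbf{157} (2013).

\bibitem[MVW84]{MVW84} C.~R. Matthews, L.~N. Vaserstein, and B.~Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. (3) \textbf{48} (1984).

\bibitem[RS24]{RS24} J.~Rickards and K.~E. Stange, \emph{Reciprocity obstructions in semigroup orbits in $\SL(2,\Z)$}, arXiv:2401.01860.

\bibitem[Sar14]{Sar14} P.~Sarnak, \emph{Notes on thin matrix groups}, in: Thin Groups and Superstrong Approximation, MSRI Publ. \textbf{61}, 2014.

\bibitem[Vau70]{Vau70} R.~C. Vaughan, \emph{On a problem of Erd\H os, Straus and Schinzel}, Mathematika \textbf{17} (1970).

\bibitem[Zha20]{Zha20} X.~Zhang, \emph{On representation of integers from thin subgroups of $\SL(2,\Z)$ with parabolics}, Int. Math. Res. Not. IMRN (2020).

\end{thebibliography}

\end{document}
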